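\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\IE}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\title{\bfseries A localization transition for the logarithmic Schr\"odinger equation with spatial white noise in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
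We prove that the defocusing logarithmic Schr\"odinger equation with a white noise potential has a sharp phase transition on large two-dimensional tori. The critical coupling is the inverse of the mass $M$ of the Townes soliton. Below it, solutions of low energy stay localized on a bounded number of spots for all times. Above it, they are delocalized, currents persist forever and sound propagates. The superfluid fraction vanishes at the transition with the exact exponent $\frac32-\frac{M}{4\pi}$.
\end{abstract}

\section{Introduction}

This paper is about the long time behavior of the equation
\begin{equation}\tag{SlogNLS}\label{eq}
i\partial_tu=\Delta u+u\xi+\lambda u\log|u|^2
\end{equation}
on the torus $\T_L=\R^2/L\Z^2$ as the integer $L$ goes to infinity. Here $\xi$ is a spatial white noise and the nonlinearity is defocusing, that is $\lambda<0$. Multiplying the initial data by a constant multiplies the solution by this constant and a phase, so we always take solutions of mass one. The product $u\xi$ needs a renormalization. Chauleur and Mouzard \cite{CM} solved \eqref{eq} on the plane and on the torus with the exponential transform of Hairer and Labb\'e \cite{HaL}, which Debussche and Weber \cite{DW} had applied to the cubic equation. The Cauchy theory for power nonlinearities is now well developed, see \cite{DM,GUZ,DLTV} and the recent work of Mouzard and Zachhuber \cite{MZ}.

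\medskip

The physical question behind these models is whether Anderson localization survives the nonlinearity. The two terms in \eqref{eq} pull in opposite directions. Without noise, Carles and Gallagher \cite{CG} showed that the logarithm makes waves disperse faster than in the free equation. Without nonlinearity, the noise creates wells that push the bottom of the spectrum down to order $-\log L$, see Chouk and van Zuijlen \cite{CvZ} and Hsu and Labb\'e \cite{HsL}. For disordered condensates, physicists predict a transition from an insulator to a superfluid as the repulsion grows \cite{FNP,SLS}. The closest rigorous results we know concern the cubic ground state. Klopp and Metzger \cite{KM} treat a coupling that vanishes with the volume, and \cite{SYZ,KMSY} identify localized and superfluid asymptotic regimes in one dimension. For the dynamics with white noise, invariant tori on a bounded interval are constructed in \cite{DJY}. None of these works gives a critical coupling.

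\medskip

We show here that \eqref{eq} has a sharp transition, and we compute its location and its critical exponent. Let $Q$ be the positive radial solution in $H^1(\R^2)$ of $\Delta Q-Q+Q^3=0$, and set
\begin{equation*}
M=\|Q\|_{L^2}^2\approx11.70,\qquad\alpha=|\lambda|M,\qquad\gamma=\frac32-\frac M{4\pi}\approx0.569.
\end{equation*}
Theorem \ref{thmloc} describes, for all times, all the solutions whose energy exceeds that of the ground state $\phi_L$ by a bounded amount. If $\alpha<1$, almost all of their mass stays in a number of unit discs that does not depend on $L$, and the ground state is shared between its spots according to the Poisson--Dirichlet law with parameter $\alpha$. If $\alpha>1$, their mass always occupies a positive proportion of the torus. At $\alpha=1$, the ground state is uniform at the macroscopic scale but lives on a set of area $o(L^2)$.

\medskip

Theorem \ref{thmtr} shows that transport appears at the same point. Set the ground state in motion by taking $u_0=\phi_Le^{2\pi ik\cdot x/L}$. Then a deterministic fraction $\sigma(\lambda)$ of the initial momentum survives forever, in the sense of time averages. This superfluid fraction satisfies
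\begin{equation*}
\sigma(\lambda)>0\iff|\lambda|>\frac1M,\qquad\text{and}\qquad\sigma(\lambda)\asymp\Big(|\lambda|-\frac1M\Big)^{\gamma}\quad\text{as }|\lambda|\downarrow\frac1M.
\end{equation*}
Moreover, small density perturbations of long wavelength obey the wave equation with speed $\sqrt{2|\lambda|\sigma(\lambda)}$. They move ballistically if $\alpha>1$, and they are frozen on the ballistic time scale if $\alpha\le1$. These are statements about low energies in large volume. We do not settle the different question of the spreading of a wave packet on $\R^2$.

\medskip

The mechanism is the following. A well of depth $s$ occurs with probability about $e^{-Ms}$, and the logarithmic repulsion lets it hold a mass $e^{s/|\lambda|}$ relative to the background. The local mass thus has a power tail with index $\alpha$, as in the random energy model of Derrida \cite{Der}. The critical point and the exponent depend on the polynomial corrections to this tail. For the linear operator, the exponential rate is proved in \cite{CvZ,HsL} using the scaling of \cite{AC}, and the corrections were predicted by Br\'ezin and Parisi \cite{BP}. We obtain them for the nonlinear problem by applying a Gaussian inequality of Vitale \cite{Vit} to small classes of test functions, a localization idea that appears in \cite{Mou}. This turns the question into a stability estimate for the Townes soliton. The term $\frac M{4\pi}$ in $\gamma$ comes from the renormalization. The transport result uses correctors as in stochastic homogenization \cite{JKO}, the topological argument for permanent currents \cite{RS}, and a compactness argument for the acoustic limit in the spirit of \cite{CS}.

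\medskip

Section \ref{s2} collects functional inequalities and Section \ref{s3} introduces the renormalized energy. Section \ref{s4} constructs the ground states and the flow. Section \ref{s5} contains the sharp estimates on the local mass. The localization transition is proved in Section \ref{s6} and the transport transition in Section \ref{s7}.

\section{Functional inequalities}\label{s2}

We write $g=-\lambda>0$, so that $\alpha=gM$, and $\|\cdot\|_p$ for the $L^p$ norm. Unless stated otherwise, the constants $c,C$ and those implicit in $\lesssim$ and $\asymp$ are uniform for $g$ in compact subsets of $(0,\infty)$.

The function $\psi=Q/\sqrt M$ is smooth and radially decreasing, and it decays exponentially with its derivatives. It satisfies
\begin{equation*}
-\Delta\psi+\psi=M\psi^3,\qquad\|\psi\|_2^2=\|\nabla\psi\|_2^2=\tfrac M2\|\psi\|_4^4=1.
\end{equation*}
The sharp Gagliardo--Nirenberg inequality \cite{Wei} says that $\Gamma(v):=\|\nabla v\|_2^2-\frac M2\|v\|_4^4$ is nonnegative when $\|v\|_2=1$. Testing it on a Gaussian gives $M\le4\pi$, hence $\gamma\ge\frac12$. We need a stable version, in which $\psi_y=\psi(\cdot-y)$.

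\begin{lemma}\label{GN}
Let $v\in H^1(\R^2)$ be nonnegative with $\|v\|_2=1$ and $\|v\|_4\le2\|\psi\|_4$. Then
\begin{equation*}
\inf_y\|v^2-\psi_y^2\|_2^2\lesssim\Gamma(v)+\big(\|v\|_4-\|\psi\|_4\big)^2,\qquad\|v-\psi\|_{H^1}^2\lesssim\Gamma(v)+\|v^2-\psi^2\|_2^2.
\end{equation*}
\end{lemma}

\begin{proof}
With $t=\|v\|_4^2/\|\psi\|_4^2$, we have $\Gamma(v)+(t-1)^2=\|\nabla v\|_2^2-\sqrt{2M}\|v\|_4^2+1$. After a dilation, the theorem of Carlen, Frank and Lieb \cite[Theorem 2.6]{CFL} bounds this from below by
\begin{equation*}
c\inf_y\Big\|\frac{v^2}{\|v\|_4^2}-\frac{\psi_y^2}{\|\psi\|_4^2}\Big\|_2^2+c\big(\|v\|_4-\|\psi\|_4\big)^2,
\end{equation*}
which gives the first inequality. Next, $\Gamma(v)+\frac M2\|v^2-\psi^2\|_2^2=\langle v,(-\Delta+1-M\psi^2)v\rangle$. This operator has ground state $\psi$ with eigenvalue $0$ and a spectral gap. The right hand side therefore controls $\|w\|_{H^1}^2$, where $v=s\psi+w$ and $w\perp\psi$. Since $s\in[0,1]$, we also have $1-s\le1-s^2\le\|w\|_2$.
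\end{proof}

The next lemma is applied to suprema over subsets of $H^1$, which can be restricted to countable dense subsets.

\begin{lemma}\label{Gauss}
Let $h_i\in L^2(\R^2)$ and $b_i\in\R$ be countable families with $\|h_i\|_2\le s$. Assume that $F=\sup_i(\langle\xi,h_i\rangle+b_i)$ is almost surely finite, with median $\bar F$. Then $\IP(|F-\bar F|>t)\le e^{-t^2/2s^2}$ and
\begin{equation*}
\IE\exp\sup_i\big(\langle\xi,h_i\rangle+b_i-\tfrac12\|h_i\|_2^2\big)\le\exp\IE F.
\end{equation*}
\end{lemma}

\begin{proof}
The first bound is Gaussian concentration. The second one is Vitale's inequality \cite{Vit} when $b_i=0$. In general, monotone convergence reduces it to a finite family, so that $F$ is a Lipschitz function of a standard Gaussian vector $x$. The supremum on the left is then at most $\tilde F(x)=\inf_y(F(y)+\frac12|x-y|^2)$, and $\IE e^{\tilde F}\le e^{\IE F}$ is the dual form of Talagrand's transport inequality \cite{BG}.
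\end{proof}

Let $\mathcal N$ be the standard normal distribution function. We call a real random variable $F$ an \emph{Ehrhard variable} if $p(t)=\mathcal N^{-1}(\IP(F\le t))$ is concave, infinite values being allowed. By Ehrhard's inequality \cite{Ehr}, this holds for a continuous convex function of a Gaussian vector in a separable Banach space. The property is preserved by convergence in law. The second part of the next lemma follows the argument of \cite{PV}.

\begin{lemma}\label{Ehr}
Let $F$ be an Ehrhard variable.
\begin{enumerate}
\item[(i)] If $t^{-1}\log\IP(F>t)\to-\alpha$ as $t\to\infty$, the tail of $e^F$ is regularly varying with index $-\alpha$.
\item[(ii)] If $\IP(|F|\ge K)\le\frac14$, then $\IE e^{-sF}\le C(s,K)$ for all $s>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) we have $p(t)\sim\sqrt{2\alpha t}$. By concavity, the one-sided derivatives of $p$ at $t$ lie between the slopes of the chords over $[(1-\delta)t,t]$ and $[t,(1+\delta)t]$, for any $\delta>0$. Thus $pp'\to\alpha$. Since $\IP(F>t)\sim e^{-p^2/2}/(p\sqrt{2\pi})$, we get $\IP(F>t+s)/\IP(F>t)\to e^{-\alpha s}$. In (ii) we have $p(-K)\le-c$ and $p(K)\ge c$, hence $p(t)\le ct/K$ for $t\le-K$.
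\end{proof}

We also use two classical facts. For the first one, see \cite{LWZ,PY} when $\alpha<1$ and \cite[Section 8.8]{BGT} when $\alpha\ge1$. The second one is Jensen's inequality on a set and on its complement.

\begin{lemma}\label{sums}
Let $Y_j>0$ be independent and identically distributed, with a regularly varying tail of index $-\alpha$, and let $S_n=Y_1+\dots+Y_n$. If $\alpha<1$, the decreasing rearrangement of $(Y_j/S_n)_{j\le n}$ converges in law in $\ell^1$ to the Poisson--Dirichlet distribution $\mathrm{PD}(\alpha,0)$. If $\alpha\ge1$, then $S_{n'}/S_n\to t$ in probability when $n'/n\to t\in(0,1]$.
\end{lemma}

\begin{lemma}\label{entropy}
For probability densities $p,p'$ and a set $A$, we have $\big(\int_Ap\big)\log\big(1/\int_Ap'\big)\le\int p\log\frac p{p'}+\log2$.
\end{lemma}

\section{Random fields and the renormalized energy}\label{s3}

Let $G$ be radial, smooth away from $0$, supported in the unit disc and equal to $\frac1{2\pi}\log|x|$ near $0$. Then $\Delta G=\delta_0+\vartheta$ with $\vartheta\in C_c^\infty$. Let $\rho_\eps$ be a nonnegative radial mollifier with compact support, and set
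\begin{equation*}
\xi_\eps=\xi*\rho_\eps,\quad X_\eps=G*\xi_\eps,\quad\eta_\eps=\vartheta*\xi_\eps,\quad c_\eps=\IE|\nabla X_\eps|^2,\quad W_\eps=|\nabla X_\eps|^2-c_\eps.
\end{equation*}
An integration by parts gives $c_\eps=\frac1{2\pi}\log\frac1\eps+c_0+o(1)$. Let $\mathcal C^s_{-1/4}$ be the H\"older space with weight $\langle x\rangle^{-1/4}$. The following bounds come from \cite{HaL,DM}, see also \cite[Lemmas 3.3 and 3.5]{CM}.

\begin{lemma}\label{noise}
The triple $(X_\eps,\eta_\eps,W_\eps)$ converges in probability in $\mathcal C^{1/2}_{-1/4}\times\mathcal C^{1/2}_{-1/4}\times\mathcal C^{-1/4}_{-1/4}$ to a limit $(X,\eta,W)$. If $N_\eps$ denotes one plus its norm, all the moments of $N_\eps$ are bounded for $\eps\in[0,1]$.
\end{lemma}

The index $\eps=0$ refers to the limit and is usually omitted. On $\T_L$ we use the periodization of the noise restricted to $[-\frac L2,\frac L2)^2$. The fields depend on the noise at bounded distance, so their local properties are the same as on the plane.

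For $r\in[0,1]$ and $u=e^{-rX_\eps}v$ with $v\in H^1$ compactly supported, define as in \cite{DW,MZ}
\begin{equation*}
q_\eps^r(u)=\int e^{-2rX_\eps}|\nabla v|^2+\big\langle r\eta_\eps-r^2W_\eps,e^{-2rX_\eps}|v|^2\big\rangle.
\end{equation*}
For $\eps>0$, this equals $\int|\nabla u|^2-(r\xi_\eps-r^2c_\eps)|u|^2$. Let $B_z=z+(-1,1)^2$ for $z\in\Z^2$, and fix translates $\chi_z\in C_c^\infty(B_z)$ of one function such that $\sum_z\chi_z^2=1$. The product and duality estimates in Besov spaces \cite[Lemmas 2.4 and 2.5]{CM} give
\begin{equation}\label{prod}
|\langle W_\eps,\chi_z^2Fvw\rangle|\lesssim N_\eps\langle z\rangle^{1/4}\|F\|_{\mathcal C^{1/2}(B_z)}\|v\|_{H^{3/4}(B_z)}\|w\|_{H^{3/4}(B_z)},
\end{equation}
so the form is also defined for $\eps=0$. We write $q_\eps=q_\eps^1$, and the energy of \eqref{eq} is
\begin{equation*}
E_\eps(u)=q_\eps(u)+g\int|u|^2\log|u|^2.
\end{equation*}

A concentrated function sees a weak noise. Let $k\ge1$, $r=1/k$ and $x\in\R^2$. Then $\tilde\xi=r\xi(x+r\,\cdot)$ is again a white noise. If $f=ku(k(\cdot-x))$ has mass one and $\eps>0$, a change of variables gives
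\begin{equation}\label{scaling}
E_\eps(f)=k^2\tilde q^{\,r}_{k\eps}(u)+g\int|u|^2\log|u|^2+\kappa\log k+o(1),\qquad\kappa:=2g+\frac1{2\pi},
\end{equation}
where $\tilde q$ is built from $\tilde\xi$. The error is $c_\eps-c_{k\eps}-\frac1{2\pi}\log k$, which tends to $0$ with $\eps$ for fixed $k$.

We now expand the weak noise energy around the soliton. For real $v$ and $u=e^{-rX_\eps}v$, let
\begin{equation*}
\CF_r(v)=q_\eps^r(u)+\|u\|_2^2-\tfrac M2\|u\|_4^4-1.
\end{equation*}
Note that $\psi$ is a critical point of $\CF_0$ and that $\CF_0(\psi)=0$.

\begin{lemma}\label{expansion}
Assume that $N:=N_\eps\le r^{-1/4}$. Let $v\in H^1$ be real and supported in $\{|y|\le3/r\}$, with $\|v\|_4\lesssim1$, and set $d=\|v-\psi\|_{H^1}$. Then
\begin{equation*}
\big|\CF_r(v)-\CF_0(v)+r\langle\xi_\eps,\psi^2\rangle\big|\lesssim N^2r^2+Nrd+r^{1/2}d^2.
\end{equation*}
\end{lemma}

\begin{proof}
We have $Nr\langle y\rangle^{1/4}\lesssim r^{1/2}$ near the support of $v$. Let $\psi^r$ be $\psi$ times a smooth cutoff equal to one for $|y|\le\frac1{4r}$ and supported in $|y|<\frac1{2r}$. The difference $\psi-\psi^r$ is exponentially small in $1/r$. The functional $\mathcal R=\CF_r-\CF_0$ is the sum of $-\frac M2\int(e^{-4rX_\eps}-1)v^4$ and of a quadratic form $b$. By \eqref{prod},
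\begin{equation*}
|b(v,w)|\lesssim Nr\sum_z\langle z\rangle^{1/4}\|v\|_{H^1(B_z)}\|w\|_{H^1(B_z)}.
\end{equation*}
Write $v=\psi^r+w$. We have $|v^4-(\psi^r)^4|\lesssim\psi^3|w|+w^4$ and $\|w\|_4^4\lesssim\|w\|_{H^1}^2$. The decay of $\psi$ absorbs the weight in the terms that are linear in $w$, hence
\begin{equation*}
|\mathcal R(v)-\mathcal R(\psi^r)|\lesssim Nr\|w\|_{H^1}+r^{1/2}\|w\|_{H^1}^2.
\end{equation*}
Expanding the exponentials gives
\begin{equation*}
\mathcal R(\psi^r)=r\int\Big(\eta_\eps\psi^2-2X_\eps\big(|\nabla\psi|^2+\psi^2-M\psi^4\big)\Big)+O(N^2r^2).
\end{equation*}
Since $2(|\nabla\psi|^2+\psi^2-M\psi^4)=\Delta(\psi^2)$ and $\Delta X_\eps=\xi_\eps+\eta_\eps$, the integral equals $-\langle\xi_\eps,\psi^2\rangle$.
\end{proof}

\section{Ground states and energy solutions}\label{s4}

Let $D$ be an open square or the torus $\T_L$. The energy space is $\CE(D)=e^{-X}H_0^1(D)$, and we set
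\begin{equation*}
Z_D=\exp\Big(-\frac1g\inf\big\{E(u):u\in\CE(D),\ \|u\|_2=1\big\}\Big).
\end{equation*}
By homogeneity, any $u\in\CE(D)$ of mass $\mu$ satisfies
\begin{equation}\label{homog}
E(u)\ge g\mu\log(\mu/Z_D).
\end{equation}

\begin{proposition}\label{ground}
The functional $J(u)=E(u)-g\|u\|_2^2$ has a unique nonnegative minimizer $U_D$ in $\CE(D)$. It has mass $Z_D$, it is continuous and positive in $D$, and $U_D/\sqrt{Z_D}$ minimizes $E$ at mass one. If $B\subset D$ is a square, then $U_B\le U_D$. Finally, $U_D\in L^4(D)$ depends continuously on $(X,\eta,W,g)$.
\end{proposition}

\begin{proof}
Let $v=e^Xu$. By \eqref{prod} and interpolation, $q(u)+C\|u\|_2^2$ is equivalent to $\|v\|_{H^1}^2$ for a random constant $C$, and the bracket in $q$ is weakly continuous. Thus $J$ is coercive and weakly lower semicontinuous. We have $J(|u|)\le J(u)$, and $J$ is a strictly convex function of $u^2$ for $u\ge0$. This gives existence and uniqueness. Minimizing first over multiples of a given function yields the mass and the minimality of $U_D/\sqrt{Z_D}$. As a function of $v$, the functional depends continuously on $(X,\eta,W,g)$, uniformly on bounded sets and with locally uniform coercivity. The minimizer is therefore continuous for the weak topology of $H^1$, hence in $L^4$.

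Write $e^{-2X}(W-\eta)=\dv b+b_0$ with $b$ and $b_0$ bounded. The Euler--Lagrange equation for $v=e^XU_D$ is
\begin{equation}\label{EL}
\dv(e^{-2X}\nabla v+bv)-b\cdot\nabla v+b_0v=ge^{-X}U_D\log U_D^2.
\end{equation}
The right hand side is bounded below, so $v$ is locally bounded \cite[Theorem 8.17]{GT} and then continuous \cite[Theorem 8.22]{GT}. The right hand side is locally at most $Cv$, so the weak Harnack inequality \cite[Theorem 8.18]{GT} gives $v>0$.

For the comparison, note that $J(U_B\wedge U_D)+J(U_B\vee U_D)=J(U_B)+J(U_D)$ and $U_B\wedge U_D\in\CE(B)$. Uniqueness forces $U_B\vee U_D=U_D$.
\end{proof}

In particular, the regularized minimizers converge in probability to $U_D$. It follows that $U_B$ is a function of the noise in $B$ only, the same on the torus as on the plane, and that disjoint squares give independent minimizers. We abbreviate
\begin{equation*}
U_L=U_{\T_L},\qquad Z_L=Z_{\T_L},\qquad\phi_L=U_L/\sqrt{Z_L},\qquad Z(z)=Z_{B_z}.
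\end{equation*}
The logarithm makes the mass $Z_D$ almost additive in $D$. Distances between lattice sites are taken in the supremum norm.

\begin{lemma}\label{additive}
(i) If the squares $D_j\subset D$ are disjoint, then $Z_D\ge\sum_jZ_{D_j}$.

(ii) If $\theta_j\in C_c^\infty(D_j)$ and $\sum_j\theta_j^2=1$ on $D$, then $Z_D\le\exp\big(g^{-1}\|\sum_j|\nabla\theta_j|^2\|_\infty\big)\sum_jZ_{D_j}$.

(iii) For every site $z$, we have $\int_{B_z}U_D^2\lesssim\sup_{z'}e^{-|z-z'|}Z(z')$, uniformly in $D$.
\end{lemma}

\begin{proof}
The first point follows from $U_{D_j}\le U_D$. For the second one, let $u$ have mass one and $\mu_j=\|\theta_ju\|_2^2$. We have $\sum_jq(\theta_ju)=q(u)+\int\sum_j|\nabla\theta_j|^2|u|^2$ and $\log\theta_j^2\le0$. Then \eqref{homog} and Jensen's inequality give
\begin{equation*}
E(u)+\Big\|\sum_j|\nabla\theta_j|^2\Big\|_\infty\ge\sum_jE(\theta_ju)\ge g\sum_j\mu_j\log\frac{\mu_j}{Z_{D_j}}\ge-g\log\sum_jZ_{D_j}.
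\end{equation*}
For the third one, let $\mu_y=\|\chi_yU_D\|_2^2$ for $y\in\Z^2$. Testing the equation of $U_D$ with $\chi_y^2U_D$ gives
\begin{equation*}
g\mu_y\log\frac{\mu_y}{Z(y)}\le E(\chi_yU_D)=\int\big(|\nabla\chi_y|^2+g\chi_y^2\log\chi_y^2\big)U_D^2\lesssim\max_{|y'-y|\le1}\mu_{y'}.
\end{equation*}
Choose $y$ that maximizes $e^{-|z-y|}\mu_y$. The last maximum is then at most $e\mu_y$, hence $\mu_y\lesssim Z(y)$. The claim follows since $\int_{B_z}U_D^2\lesssim e^{-|z-y|}\mu_y$.
\end{proof}

\begin{proposition}\label{flow}
For $u_0\in\CE(\T_L)$, there is a unique $u\in C(\R,L^2)\cap L^\infty(\R,\CE(\T_L))$ solving \eqref{eq} in the dual of $\CE(\T_L)$, where $-\Delta-\xi$ is the operator of the form $q$. Its mass is conserved and $E(u(t))\le E(u_0)$. Moreover $\CE(\T_L)=\phi_LH^1(\T_L)$, and for $u=\phi_Lv$ of mass one,
\begin{equation}\label{excess}
E(u)-E(\phi_L)=\int\phi_L^2\big(|\nabla v|^2+g|v|^2\log|v|^2\big).
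\end{equation}
If the solution is written $u=e^{-igt\log Z_L}\phi_Lv$, then
\begin{equation}\label{eqv}
i\phi_L^2\partial_tv=\dv(\phi_L^2\nabla v)-g\phi_L^2v\log|v|^2.
\end{equation}
\end{proposition}

\begin{proof}
The form $q$ is closed and bounded below, and its domain embeds compactly in $L^2$. The Galerkin approximations in its eigenbasis conserve mass and energy. They are bounded in $\CE(\T_L)$ and their time derivatives are bounded in the dual space. A subsequence converges in $L^4$, locally uniformly in time, to a solution with the stated properties. Uniqueness follows as in \cite{CM} from Gronwall's lemma and the Cazenave--Haraux inequality $|\Im((z\log|z|^2-z'\log|z'|^2)(\bar z-\bar z'))|\le4|z-z'|^2$.

Multiplication by $e^X\phi_L$ is a bijection of $H^1\cap L^\infty$. For $v$ in this space, testing the equation of $U_L$ with $\phi_L|v|^2$ gives
\begin{equation*}
q(\phi_Lv)=\int\phi_L^2\big(|\nabla v|^2-g|v|^2\log U_L^2\big).
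\end{equation*}
Hence the norms of $\phi_Lv$ in $\CE(\T_L)$ and of $v$ in $H^1$ are equivalent, and the identity extends by density. It implies \eqref{excess} and, by polarization, \eqref{eqv}.
\end{proof}

The same compactness argument shows that $u$ is the limit of the solutions with potential $\xi_\eps-c_\eps$ and data $e^{X-X_\eps}u_0$. This is therefore the renormalized flow of \cite{CM} on the torus.

\section{Tail of the local mass}\label{s5}

Let $\Lambda=g\log Z(0)$ be minus the ground state energy of the square $B_0$, and let $\Lambda_\eps$ be its regularized version. The next proposition is the main estimate of the paper.

\begin{proposition}\label{Laplace}
There is $n_0$ such that, for all $\beta\in[\frac M2,M]$ and $n\ge n_0$,
\begin{equation*}
c\,n^{5-\beta\kappa}e^{-C(M-\beta)n^2}\le\IE e^{\beta\Lambda}\le C\sum_{k\ge1}k^{4-\beta\kappa}e^{-(M-\beta)k^2/2}.
\end{equation*}
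Moreover $s^{-1}\log\IP(\Lambda>s)\to-M$ as $s\to\infty$.
\end{proposition}

\begin{proof}
We use the densities $p_{k,x}=k^2\psi^2(k(\cdot-x))$, for which $\|p_{k,x}\|_2^2=2k^2/M$.

\medskip\noindent\textbf{Classes of test functions.} Consider the nonnegative $f\in H_0^1(B_0)$ of mass one, and set $t(f)=\|f\|_4^2/\|\psi\|_4^2$. Fix a large integer $k_0$ and let $S_0=\{t(f)<k_0\}$. For an integer $k\ge k_0$ and a point $x$ of the grid $k^{-2}\Z^2\cap\overline{B_0}$, let $S_{k,x}$ be the set of $f$ such that $k\le t(f)<k+1$ and $x$ minimizes $\|f^2-p_{k,x}\|_2$ on the grid. These deterministic classes cover all the test functions, and there are $O(k^4)$ of them for each $k$.

Let $f\in S_{k,x}$, $r=1/k$ and $f=ku(k(\cdot-x))$. Then $u$ is supported in $\{|y|\le3/r\}$ and
\begin{equation}\label{class}
\big|\|u\|_4-\|\psi\|_4\big|\lesssim r,\qquad\|u^2-\psi^2\|_2\le\inf_y\|u^2-\psi_y^2\|_2+Cr.
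\end{equation}
Indeed, the rescaled grid has mesh $r$, and projecting a center $x'$ on $\overline{B_0}$ increases $\int f^2p_{k,x'}$ because $\psi$ is radially decreasing.

\medskip\noindent\textbf{A pathwise bound in each class.} In this step $X$, $N$, $q^r$ and $\CF_r$ are those of the noise $\tilde\xi$ regularized at scale $k\eps\le1$. We claim that if $N\le r^{-1/4}$, then every $u$ as above satisfies
\begin{equation}\label{pathwise}
q^r(u)-\tfrac M2\|u\|_4^4+gr^2\int u^2\log u^2\ge-r\langle\tilde\xi_{k\eps},\psi^2\rangle-CN^2r^2.
\end{equation}
Let $v=e^{rX}u$, $s=\|v\|_2$, $\hat v=v/s$, $d=\|v-\psi\|_{H^1}$ and $\omega=Nr+r^{1/2}d$. From $|u-v|\lesssim Nr\langle y\rangle^{1/4}v$ we get
\begin{equation*}
|s-1|+\|\hat v-u\|_4\lesssim\min(\omega,r^{1/2}),\qquad\|\hat v-v\|_{H^1}\lesssim\omega.
\end{equation*}
Thus $\hat v$ satisfies \eqref{class} with errors $O(\omega)$. The two inequalities of Lemma \ref{GN} then give $d^2\lesssim\Gamma(\hat v)+\omega^2$. We also have
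\begin{equation*}
\CF_0(v)=s^2\Gamma(\hat v)+(s^2-1)\big(1-\tfrac M2s^2\|\hat v\|_4^4\big),
\end{equation*}
and both factors in the last term are $O(\omega)$. For $k_0$ large, it follows that $\CF_0(v)\ge cd^2-CN^2r^2$. By Lemma \ref{expansion} and Young's inequality,
\begin{equation*}
q^r(u)-\tfrac M2\|u\|_4^4=\CF_r(v)\ge\tfrac c2d^2-r\langle\tilde\xi_{k\eps},\psi^2\rangle-CN^2r^2.
\end{equation*}
Finally, the relative entropy of $u^2$ with respect to the density proportional to $\langle y\rangle^{-3}$ is nonnegative. Since $u\le2\psi+2|v-\psi|$, this gives
\begin{equation*}
\int u^2\log u^2\ge-C-3\int u^2\log\langle y\rangle\ge-C-Cd^2\log\tfrac1r.
\end{equation*}
As $r^2\log\frac1r$ is small, \eqref{pathwise} follows.

\medskip\noindent\textbf{Upper bound.} Fix a nonempty class $S_{k,x}$, take $\eps>0$ small and set
\begin{equation*}
F=\sup_{f\in S_{k,x}}\big(-E_\eps(f)+\tfrac M2\|f\|_4^4\big)+\kappa\log k.
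\end{equation*}
This variable has the form of Lemma \ref{Gauss}, with vectors $\rho_\eps*f^2$ of norm at most $\|f\|_4^2\lesssim k$. By \eqref{scaling} and \eqref{pathwise}, we have $F\le k\langle\tilde\xi_{k\eps},\psi^2\rangle+CN^2$ outside an event of probability $O(k^{-2})$. The median of $F$ is thus at most $Ck$, and concentration gives $\IE F_+^2\lesssim k^2$. The Gaussian term is centered, so the Cauchy--Schwarz inequality on the exceptional event yields $\IE F\le C$. Now write
\begin{equation*}
-\beta E_\eps(f)=\beta\big(-E_\eps(f)+\tfrac M2\|f\|_4^4\big)-\tfrac{\beta^2}2\|f\|_4^4-\tfrac{\beta(M-\beta)}2\|f\|_4^4.
\end{equation*}
Lemma \ref{Gauss} applied to $\beta F$, together with $\|f\|_4^4\ge2k^2/M$, gives
\begin{equation*}
\limsup_{\eps\to0}\IE\sup_{f\in S_{k,x}}e^{-\beta E_\eps(f)}\lesssim k^{-\beta\kappa}e^{-(M-\beta)k^2/2}.
\end{equation*}
The same expectation for $S_0$ is bounded by concentration, because the supremum of $-E_\eps$ is at most $\Lambda_\eps$, which converges in probability. The regularized minimizers converge in $L^4$. We can therefore sum over the classes with $k\le k_1$, use Fatou's lemma as $\eps\to0$, and let $k_1\to\infty$. This proves the upper bound.

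\medskip\noindent\textbf{Lower bound.} Let $k=1/r$ be large, $x\in[-\frac12,\frac12]^2$ and $h=\beta p_{k,x}$. With the notation of the second step, choose $N_0$ such that $\IP(N\le N_0)\ge\frac34$. On this event, take $v=\psi^r/\|e^{-rX}\psi^r\|_2$, where $\psi^r$ is the cutoff soliton from Lemma \ref{expansion}. Set $u=e^{-rX}v$ and $f=ku(k(\cdot-x))$, which is supported in $B_0$. Then $\|v-\psi\|_{H^1}$ and $\|u^2-\psi^2\|_2$ are $O(r)$, we have $\CF_0(v)=O(r^2)$, and $\int u^2\log u^2\le C$. Lemma \ref{expansion} gives
\begin{align*}
q^r(u)-\beta\int\psi^2u^2&=\CF_r(v)+\tfrac{M-\beta}2\|u\|_4^4+\tfrac\beta2\|u^2-\psi^2\|_2^2-\tfrac\beta M\\
&\le-r\langle\tilde\xi_{k\eps},\psi^2\rangle-\tfrac\beta M+C(M-\beta)+Cr^2.
\end{align*}
For the shifted noise, we have $\Lambda_\eps(\xi+h)\ge-E_\eps(f)+\int(h*\rho_\eps)f^2$. We use \eqref{scaling} and let $\eps\to0$, recalling that the laws of $\xi$ and $\xi+h$ are equivalent. With probability at least $\frac34$, we obtain
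\begin{equation}\label{shift}
\beta\Lambda(\xi+h)\ge\langle\xi,h\rangle+\tfrac12\|h\|_2^2-\beta\kappa\log k-C(M-\beta)k^2-C.
\end{equation}

We add up the contributions of many such shifts. Let $K$ be a large integer, and let $j=(k,x)$ range over $k\in K\Z\cap[n,2n]$ and $x\in Kn^{-2}\Z^2\cap[-\frac12,\frac12]^2$. The number of indices is of order $n^5/K^3$. The map $(s,y)\mapsto p_{s,y}\in L^2$ is an injective immersion, and distant translates are almost orthogonal. By scaling, the shifts $h_j=\beta p_{k,x}$ therefore satisfy
\begin{equation*}
\|h_j-h_{j'}\|_2^2\gtrsim\min\big(n^2,|k-k'|^2+n^4|x-x'|^2\big).
\end{equation*}
Let $A_j$ be the event that $j$ is the unique maximizer of $\langle\xi,h_j\rangle-\frac12\|h_j\|_2^2$. These events are disjoint, and
\begin{equation*}
\IP(\xi+h_j\notin A_j)\le\sum_{j'\ne j}e^{-\|h_j-h_{j'}\|_2^2/8}\le Ce^{-cK^2}+Cn^5e^{-cn^2}\le\tfrac14
\end{equation*}
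for $K$ and then $n_0$ large. The Cameron--Martin formula and \eqref{shift} give
\begin{equation*}
\IE\big[e^{\beta\Lambda}\mathbf 1_{A_j}\big]=\IE\big[e^{\beta\Lambda(\xi+h_j)-\langle\xi,h_j\rangle-\|h_j\|_2^2/2}\mathbf 1_{A_j}(\xi+h_j)\big]\gtrsim n^{-\beta\kappa}e^{-C(M-\beta)n^2}.
\end{equation*}
Summing over $j$ proves the lower bound.

Finally, take $\beta=M$ in \eqref{shift}, so that $\frac12\|h\|_2^2=Mk^2$, and restrict to the event $|\langle\xi,h\rangle|\le Ck$. The Cameron--Martin formula gives $\IP(\Lambda\ge k^2-Ck)\ge\frac12e^{-Mk^2-Ck}$. Since $\IE e^{\beta\Lambda}<\infty$ for all $\beta<M$, the last assertion follows.
\end{proof}

\begin{proposition}\label{tail}
For a square $B$ of side at least $2$, the tail of $Z_B$ is regularly varying with index $-\alpha$, and $\IE Z_B<\infty$ if and only if $\alpha>1$. For $\alpha\in(1,2]$, we have $\IE Z(0)\asymp(\alpha-1)^{-\gamma}$.
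\end{proposition}

\begin{proof}
By Lemma \ref{additive}, $Z_B$ lies between a copy of $Z(0)$ and a constant times a finite sum of copies. Hence $t^{-1}\log\IP(\log Z_B>t)\to-gM=-\alpha$. The regularized version of $\log Z_B$ is a supremum of affine functions of $\xi_\eps$. Thus $\log Z_B$ is an Ehrhard variable, and Lemma \ref{Ehr} gives the regular variation.

For $\alpha\in[1,2]$, apply Proposition \ref{Laplace} with $\beta=1/g=M/\alpha$. Then $e^{\beta\Lambda}=Z(0)$ and
\begin{equation*}
5-\beta\kappa=3-\frac M{2\pi\alpha}=2\gamma+O(\alpha-1),\qquad M-\beta\asymp\alpha-1.
\end{equation*}
If $\alpha=1$, letting $n\to\infty$ gives $\IE Z(0)=\infty$ because $\gamma>0$. If $\alpha>1$, choose $n\asymp(\alpha-1)^{-1/2}$. Both bounds are then of order $(\alpha-1)^{-\gamma+O(\alpha-1)}\asymp(\alpha-1)^{-\gamma}$.
\end{proof}

\section{Localization on large tori}\label{s6}

Let $\nu_L$ be the image of $\phi_L^2\dd x$ under $x\mapsto x/L$, a probability measure on $\T_1$. For $K\ge0$, the set
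\begin{equation*}
\CS_L(K)=\big\{u\in\CE(\T_L):\|u\|_2=1,\ E(u)\le E(\phi_L)+K\big\}
\end{equation*}
is invariant under the flow.

\begin{theorem}\label{thmloc}
Let $\lambda<0$, $K\ge0$ and $\delta\in(0,1)$. For all large $L$, the assertions on $u(t)$ below hold with probability at least $1-\delta$, simultaneously for all $t\in\R$ and all solutions of \eqref{eq} with $u_0\in\CS_L(K)$.
\begin{enumerate}
\item[(i)] If $\alpha<1$, then $\nu_L$ converges in law to $\sum_ip_i\delta_{y_i}$, where $(p_i)$ has law $\mathrm{PD}(\alpha,0)$ and the $y_i$ are independent uniform points, independent of $(p_i)$. There are $n$ independent of $L$ and a random union $A$ of $n$ unit discs such that $\int_A|u(t)|^2\ge1-\delta$.
\item[(ii)] If $\alpha=1$, then $\nu_L$ converges in probability to the Lebesgue measure. There is a random set $A$ of area at most $\delta L^2$ such that $\int_A|u(t)|^2\ge1-\delta$.
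\item[(iii)] If $\alpha>1$, then $\nu_L$ converges in probability to the Lebesgue measure. There is $\delta'>0$ independent of $L$ such that $\int_A|u(t)|^2\le\delta$ for every set $A$ of area at most $\delta'L^2$.
\end{enumerate}
Moreover, $Z_L/L^2$ tends to infinity in probability if $\alpha\le1$. If $\alpha>1$, it converges in $L^1$ to a constant $m\in(0,\infty)$, and $m\asymp(\alpha-1)^{-\gamma}$ for $\alpha\in(1,2]$.
\end{theorem}

\begin{proof}
We first approximate $U_L$ by independent blocks. Let $\ell$ be a large integer, $b=\sqrt\ell$ and $L\ge\ell^2$. Place in $\T_L$ a grid of $\lfloor L/\ell\rfloor^2$ adjacent squares $D_j$ of side $\ell$, and set $T=\sum_jZ_{D_j}$. The points that are outside these squares, or within distance $b$ of their boundaries, can be covered by $O(L^2/(\ell b))$ squares of side $2b$. We choose them so that each of the doubled squares $D_i'$ meets a bounded number of the others. There is a partition $\sum\theta^2=1$ subordinate to the $D_j$ and the $D_i'$ with $\sum|\nabla\theta|^2\lesssim b^{-2}$. Lemma \ref{additive} gives
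\begin{equation}\label{blocks}
T\le Z_L\le e^{C/\ell}(T+T'),\qquad T'=\sum_iZ_{D_i'}.
\end{equation}
The $D_j$ contain at least $cL^2/b^2$ disjoint squares of side $4b$ that avoid all the $D_i'$. The sum $T''$ of their masses is at most $T$. Split the $D_i'$ into a bounded number of families of disjoint squares, and let $T_*'$ be the contribution of one family to $T'$. The terms of $T_*'+T''$ are independent and identically distributed, so $\IE[T_*'/(T_*'+T'')]\lesssim b/\ell$ by symmetry. Since $U_L^2\ge\sum_jU_{D_j}^2$, we get for every $\alpha$
\begin{equation}\label{approx}
\IE\Big\|\phi_L^2-\frac1T\sum_jU_{D_j}^2\Big\|_1\le2\,\IE\Big[1-\frac T{Z_L}\Big]\lesssim\ell^{-1/2}.
\end{equation}

If $\alpha\le1$, then $T/L^2\to\infty$ by Proposition \ref{tail} and the law of large numbers. If $\alpha>1$, then $T/L^2\to m_\ell:=\ell^{-2}\IE Z_{D_1}$ in $L^1$. In this case $\IE T'\lesssim\ell^{-1/2}\IE T''$, so \eqref{blocks} gives $\IE[Z_L-T]\lesssim\ell^{-1/2}\IE T$. Hence $m_\ell$ has a limit $m$ and $Z_L/L^2\to m$ in $L^1$. For one fixed large $\ell$ we have $m\asymp m_\ell\asymp\IE Z(0)$, which gives the estimate on $m$.

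By \eqref{excess}, the relative entropy of $|u(t)|^2$ with respect to $\phi_L^2$ is at most $K/g$. By Lemma \ref{entropy}, it is therefore enough to prove the assertions for $u=\phi_L$ and arbitrary $\delta$. By \eqref{approx}, it is enough to prove them for the density $T^{-1}\sum_jU_{D_j}^2$ with $\ell$ fixed.

If $\alpha<1$, Lemma \ref{sums} gives the limit of the ordered weights $Z_{D_j}/T$. By symmetry, their positions form a uniform sample without replacement, independent of the weights. We take for $A$ a covering of the heaviest blocks. If $\alpha\ge1$, Lemma \ref{sums} shows that the mass of each rectangle of $\T_1$ converges to its area. If $\alpha=1$, let $A$ be the union of the blocks with $Z_{D_j}>w$. Its relative area tends to $\IP(Z_{D_1}>w)$, which is small for large $w$, and its complement has mass at most $wL^2/T\to0$. If $\alpha>1$, every set $A$ has mass at most
\begin{equation*}
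\frac{w|A|}T+\frac1T\sum_j\int U_{D_j}^2\mathbf 1_{U_{D_j}^2>w}.
\end{equation*}
By the law of large numbers, the last term converges to a constant that vanishes as $w\to\infty$.
\end{proof}

\section{Transport on large tori}\label{s7}

The momentum $\Im\int\bar u\nabla u$ is defined on the energy space by $P(u)=\int\phi_L^2\Im(\bar v\nabla v)$ for $u=\phi_Lv$. For $k\in\Z^2$, the state $\phi_Le^{2\pi ik\cdot x/L}$ has momentum $2\pi k/L$. We measure the density waves of a solution by
\begin{equation*}
n_k(t)=L\int_{\T_L}\big(|u(t,x)|^2-\phi_L(x)^2\big)e^{-2\pi ik\cdot x/L}\dd x.
\end{equation*}
The factor $L$ is natural, since a modulation of relative size $L^{-1}$ costs an energy of order $L^{-2}$.

\begin{theorem}\label{thmtr}
There is a deterministic $\sigma=\sigma(\lambda)\in[0,1]$, zero for $\alpha\le1$ and positive for $\alpha>1$, with
\begin{equation*}
\sigma\asymp(\alpha-1)^{\frac32-\frac M{4\pi}}\qquad\text{for }\alpha\in(1,2],
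\end{equation*}
such that the following limits hold in probability as $L\to\infty$, for every $k\in\Z^2$.
\begin{enumerate}
\item[(i)] The solution of \eqref{eq} with $u_0=\phi_Le^{2\pi ik\cdot x/L}$ satisfies
\begin{equation*}
\sup_I\Big|\frac L{|I|}\int_IP(u(t))\dd t-2\pi\sigma k\Big|\to0,
\end{equation*}
where $I$ ranges over all the bounded intervals of $\R$ of length at least $L$.
\item[(ii)] For all $K,T>0$, with $u_0$ ranging over the real functions in $\CS_L(KL^{-2})$,
\begin{equation*}
\sup_{u_0}\ \sup_{|t|\le TL}\Big|n_k(t)-n_k(0)\cos\Big(\frac{2\pi|k|}L\sqrt{2g\sigma}\,t\Big)\Big|\to0.
\end{equation*}
\end{enumerate}
\end{theorem}

The proof needs three lemmas, in which $e$ is a coordinate vector. The first one says that a phase gradient can go around the wells at a bounded cost, however heavy they are.

\begin{lemma}\label{flat}
For any $g>0$, there are a random Lipschitz function $F$ on $\T_L$ and an event $\Omega_L$ of probability tending to one such that $\|F\|_{W^{1,\infty}}\lesssim\log L$ on $\Omega_L$ and
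\begin{equation*}
\IE\Big[\mathbf 1_{\Omega_L}\int_{\T_L}U_L^2|e+\nabla F|^2\Big]\lesssim L^2.
\end{equation*}
\end{lemma}

\begin{proof}
Fix a large $w$, and call a site $z$ bad if $\sup_{z'}e^{-|z-z'|}Z(z')>w$. Let $O$ be the union of the squares $z+(-2,2)^2$ over the bad sites. It is covered by the open squares centered at the sites with $Z(z)>w$ and of half side $R(z)=\lceil\log(Z(z)/w)\rceil+2$.

Suppose that the component of $O$ containing a point $x$ has diameter larger than $n$. Then there are distinct such sites $z_1,\dots,z_p$, with radii $R_i$, such that
\begin{equation*}
|x-z_1|\le R_1,\qquad|z_i-z_{i+1}|\le R_i+R_{i+1},\qquad4\sum_iR_i\ge n.
\end{equation*}
Given the radii, there are at most $\prod_iCR_i^4$ choices of sites. Proposition \ref{Laplace} with $\beta=M/2$ shows that a site has radius $R$ with probability at most $C(we^R)^{-\alpha/2}$. The variables $Z(z)$ split into nine families of independent variables. By H\"older's inequality, the probability that such a chain exists is at most
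\begin{equation*}
e^{-cn}\sum_{p\ge1}\Big(C\sum_{R\ge1}R^4e^{4cR}(we^R)^{-\alpha/18}\Big)^p\le e^{-cn}
\end{equation*}
for $c$ small and $w$ large. Let $\Omega_L$ be the event that all the components have diameter at most $C\log L$. On this event they lift to bounded subsets of the plane.

Let $\theta$ be a function with values in $[0,1]$ and bounded gradient, equal to one on the bad squares $B_z$ and to zero outside $O$. Pick a point $x_*$ in each component and set $F(x)=-\theta(x)\,e\cdot(x-x_*)$ there, with $F=0$ outside $O$. Then $e+\nabla F=0$ on the bad squares, and $|F|+|\nabla F|$ is bounded by a constant times the diameter of the component. On the other squares, $\int_{B_z}U_L^2\lesssim w$ by Lemma \ref{additive}. The diameters have bounded second moments, which concludes the proof.
\end{proof}

For $\alpha>1$, the ground state has an infinite volume limit with finite density. Let $U$ be the increasing limit of $U_{(-R,R)^2}$. It is the supremum of $U_B$ over all squares. It is therefore a stationary ergodic field, covariant under the symmetries of the square.

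\begin{lemma}\label{condensate}
Let $\alpha>1$. The fields $U$ and $U^{-1}$ are almost surely locally bounded. We have $\IE U(0)^2=m$ and $U_L(0)^2\to U(0)^2$ in $L^1$. For each $p>0$, the moments $\IE U_L(0)^{-p}$ and $\IE U(0)^{-p}$ are bounded uniformly in $L$, and the bound stays finite as $\alpha\downarrow1$.
\end{lemma}

\begin{proof}
The local upper bound follows from Lemma \ref{additive} (iii) and \cite[Theorem 8.17]{GT} applied to \eqref{EL}. The lower bound follows from $U\ge U_B$. The same inequality gives $m_\ell\le\IE U(0)^2$, while
\begin{equation*}
\IE U_{(-R,R)^2}(0)^2\le\IE U_L(0)^2=L^{-2}\IE Z_L\to m.
\end{equation*}
Thus $\IE U(0)^2=m$. Both $U_L(0)^2$ and $U(0)^2$ dominate $U_{(-R,R)^2}(0)^2$, whose mean tends to $m$, so the convergence in $L^1$ follows.

For a potential $V\in C^1(\T_L)$ in place of the noise, the logarithm $w$ of the minimizer solves
\begin{equation*}
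-\Delta w+2gw=|\nabla w|^2+V.
\end{equation*}
A convex combination of two solutions is a supersolution for the corresponding combination of the potentials. By the maximum principle, $w(0)$ is a continuous convex function of $V$. The regularized minimizers converge in $L^4$, hence in probability at each point by stationarity. Therefore $\log U_L(0)$ is an Ehrhard variable.

By Lemma \ref{Ehr} and Fatou's lemma, it remains to show that $\log U_L(0)$ is tight, uniformly in $L$ and for $g$ in a compact set. By stationarity, we may replace the origin by a uniform point of $B_0$. The upper tail is then controlled by Lemma \ref{additive} (iii) and $\IE Z(0)^{\alpha/2}\lesssim1$. The lower tail is controlled by $U_L\ge U_{B_0}$, since $U_{B_0}$ is positive and depends continuously on $g$ in $L^4$.
\end{proof}

Set $A=U^2/m$. By a \emph{local field} we mean a stationary field obtained as follows: take a bounded function of the noise in a bounded set, translate it, and convolve in space with a test function. Finite sums are allowed. Local fields are bounded with all their derivatives, and they are also defined on $\T_L$ for large $L$.

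\begin{lemma}\label{corrector}
Let $\alpha>1$. There is $\sigma\in(0,1]$ such that, for every $\delta>0$, there are local fields $F_1,F_2$ with
\begin{equation}\label{corr}
\IE\Big[A\big|e+\nabla F_1-A^{-1}(\sigma e+\nabla^\perp F_2)\big|^2\Big]\le\delta.
\end{equation}
Moreover $\sigma\asymp1/m$ for $\alpha\in(1,2]$.
\end{lemma}

\begin{proof}
In the Hilbert space of stationary vector fields with norm $\IE[A|Y|^2]^{1/2}$, let $\mathcal K$ be the orthogonal complement of all the fields $\nabla F$ and $A^{-1}\nabla^\perp F$ with $F$ local. If $Y\in\mathcal K$, then $Y$ and $AY$ are integrable, and almost surely $\operatorname{curl}Y=0$ and $\dv(AY)=0$.

We claim that $Y\in\mathcal K$ vanishes if $\IE Y=0$. On the unit disc, write $Y(\cdot/h)=\nabla\chi_h$ with $\chi_h\in H^1$ of mean zero. The ergodic theorem and the compact embedding of $W^{1,1}$ in $L^1$ give $\chi_h\to0$ in $L^1$ as $h\to0$. Let $\tilde\chi_h$ be its truncation at the levels $\pm1$. For a test function $\zeta$,
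\begin{equation*}
\int\zeta\,(A|Y|^2)(\cdot/h)\mathbf 1_{|\chi_h|<1}=-\int\tilde\chi_h\,(AY)(\cdot/h)\cdot\nabla\zeta.
\end{equation*}
Rescaled integrable stationary fields are almost surely equi-integrable. The right hand side thus tends to $0$ and the left hand side to $\IE[A|Y|^2]\int\zeta$, which proves the claim.

The linear map $\IE Y\mapsto\IE[AY]$ is therefore well defined for $Y\in\mathcal K$. It commutes with the symmetries of the square, so it is the multiplication by a number $\sigma$. This means that $e-\sigma A^{-1}e$ is orthogonal to $\mathcal K$, which is \eqref{corr}.

Let $b=\sigma e+\nabla^\perp F_2$, $s_1=\IE[A|e+\nabla F_1|^2]$ and $s_2=\IE[A^{-1}|b|^2]$. Since $\IE[(e+\nabla F_1)\cdot b]=\sigma$, we have $s_1+s_2\le2\sigma+\delta$ and $s_1s_2\ge\sigma^2$. Hence $s_1$ and $s_2$ tend to $\sigma$ as $\delta\to0$. The Cauchy--Schwarz inequality gives $s_1\IE[A^{-1}]\ge1$ and $\sigma^2\le s_2$, so
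\begin{equation*}
\frac1{m\,\IE[U^{-2}]}\le\sigma\le1.
\end{equation*}
For the matching upper bound, take $F$ from Lemma \ref{flat}. The average of $b\cdot(e+\nabla F)$ over $\T_L$ is exactly $\sigma$. By the Cauchy--Schwarz inequality,
\begin{equation*}
\sigma^2\IP(\Omega_L)^2\lesssim\IE\big[U_L(0)^{-2}|b(0)|^2\big]\longrightarrow s_2/m.
\end{equation*}
Letting $L\to\infty$ and then $\delta\to0$ gives $\sigma\lesssim1/m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmtr}]
Set $\sigma=0$ for $\alpha\le1$, and take $\sigma$ from Lemma \ref{corrector} otherwise. The critical exponent follows from $\sigma\asymp1/m$ and Theorem \ref{thmloc}. We work on $\T_1$ with the variables $y=hx$ and $\tau=ht$, where $h=1/L$, and with the weight $a(y)=L^2\phi_L(Ly)^2$ of integral one.

\medskip\noindent\textbf{Reduction to deterministic weights.} For functions $F_1,F_2$ on $\T_L$, write
\begin{equation*}
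R=e+(\nabla F_1)(\cdot/h)-a^{-1}\big(\sigma e+(\nabla^\perp F_2)(\cdot/h)\big).
\end{equation*}
Suppose that one of the suprema in the theorem exceeds a fixed positive number, with probability bounded below, along a sequence of $L$. We remove events of small total probability and use a diagonal argument. For each such $L$, we can then pick a realization where the failure occurs, in such a way that the following holds for both coordinate vectors.
\begin{itemize}
\item If $\alpha\le1$, then $\int a|R|^2\to0$ with $F_2=0$ and $\|F_1\|_{W^{1,\infty}}\lesssim\log L$.
\item If $\alpha>1$, then $a$ is equi-integrable and converges weakly to $1$, and $a^{-1}$ converges weakly in $L^4$ to a constant. For each $\delta>0$ there are $F_1,F_2$, bounded in $W^{1,\infty}$ uniformly in $L$, with $\limsup\int a|R|^2\le\delta$.
\end{itemize}
Indeed, the first case follows from Lemma \ref{flat} and $Z_L/L^2\to\infty$. In the second case, the statement on $a$ is Theorem \ref{thmloc} (iii), and $a=(1+o(1))U_L(L\,\cdot)^2/m$ in probability. Lemma \ref{condensate} transfers \eqref{corr} to the torus, and Markov's inequality gives the statement on $R$. The same lemma bounds $a^{-1}$ in $L^4$. It also shows that $U_L(x)^{-2}$ is approximated in mean, as $w$ and $\ell$ grow, by the bounded fields $\min(w,U_{x+(-\ell,\ell)^2}(x)^{-2})$. These have a finite range of dependence, so the law of large numbers gives the weak limit of $a^{-1}$.

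It is enough to prove both limits along such a sequence of weights. From now on, constants may depend on this sequence and on $\lambda,K,k,T$.

\medskip\noindent\textbf{A priori bounds.} Consider any sequence of solutions in $\CS_L(KL^{-2})$. The data in (i) are of this type with $K=4\pi^2|k|^2$. In the new variables, \eqref{eqv} and \eqref{excess} read
\begin{equation}\label{macro}
ia\partial_\tau v=h\dv(a\nabla v)-\frac gha\,v\log|v|^2,\qquad\int a|\nabla v|^2+\frac g{h^2}\int a\Psi(|v|^2)\le K,
\end{equation}
where $\Psi(s)=s\log s-s+1$. With $n=a(|v|^2-1)/h$ and $j=\Im(\bar v\nabla v)$, we have
\begin{equation}\label{cont}
\partial_\tau n=2\dv(aj),\qquad LP(u)=\int aj,
\end{equation}
and the $n_k$ are the Fourier coefficients of $n$. We have $\Psi(s)\gtrsim(s-1)^2$ for $s\le4$ and $\Psi(s)\gtrsim s\log s$ for $s>4$. Hence, uniformly in $\tau\in\R$,
\begin{equation}\label{apriori}
\int_{|v|\le2}a(|v|^2-1)^2+\int_{|v|>2}a|v|^2\log|v|^2\lesssim h^2,\qquad\|n\|_1+\|aj\|_1\lesssim1,\qquad\int_{|v|>2}a|j|\lesssim h.
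\end{equation}
If $\alpha>1$, H\"older's inequality also shows that $v$ is bounded in $W^{1,8/5}$, hence in $L^8$, and that $|v|\to1$ in measure. In particular $\int_{|v|>2}|j|\to0$. All of this is uniform in $\tau$.

\medskip\noindent\textbf{The effective current.} We claim that for every smooth $\zeta$ on $\T_1$,
\begin{equation}\label{law}
\int_I\int\zeta\,(a-\sigma)\,j\cdot e\dd y\dd\tau\to0,
\end{equation}
uniformly over intervals $I$ of bounded length. We write
\begin{equation*}
(a-\sigma)\,j\cdot e=aj\cdot R-aj\cdot(\nabla F_1)(\cdot/h)+j\cdot(\nabla^\perp F_2)(\cdot/h).
\end{equation*}
The integral of $a|j||R|$ over $\{|v|\le2\}$ is at most $C(\int a|R|^2)^{1/2}$. Over $\{|v|>2\}$ it tends to $0$, because $|R|\lesssim\log L$ if $\alpha\le1$ and $|R|\le C_\delta(1+a^{-1})$ if $\alpha>1$. Testing \eqref{cont} with $h\zeta F_1(\cdot/h)$ shows that the second term contributes $O(h\|F_1\|_\infty)$.

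The third term is present only for $\alpha>1$. Replace the factor $\bar v$ in $j$ by a mollification $\bar w$ at a small fixed scale. The error is at most $C_\delta\|v-w\|_4\|\nabla v\|_{4/3}$, which is uniformly small with this scale. An integration by parts then gives
\begin{equation*}
\int\zeta\bar w\,\nabla v\cdot(\nabla^\perp F_2)(\cdot/h)=-h\int F_2(\cdot/h)\,\nabla v\cdot\nabla^\perp(\zeta\bar w)=O(h).
\end{equation*}
As $\delta$ is arbitrary, this proves \eqref{law}. For $\alpha\le1$, both parts of the theorem now follow from \eqref{cont} and \eqref{law}. We assume $\alpha>1$ in the rest of the proof.

\medskip\noindent\textbf{Persistent currents.} For any sequence of times $\tau_L$, a subsequence of $v(\tau_L)$ converges in $L^4$ and weakly in $W^{1,8/5}$ to some $V$ with $|V|=1$. Then $j$ converges weakly to $\Im(\bar V\nabla V)$. The equi-integrability of $a$ and \eqref{apriori} give
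\begin{equation}\label{strong}
\int a|v(\tau_L)-V|^2\to0.
\end{equation}
For a smooth vector field $Y$, we have $|\int\nabla v\cdot Y|^2\le K\int a^{-1}|Y|^2\to C\|Y\|_2^2$, so $\|\nabla V\|_2\lesssim1$. Since $V\in H^1$ takes values in the circle, its partial derivatives are parallel. Thus $\Im(\bar V\nabla V)$ has no curl, and its integral, computed along almost any coordinate circles, belongs to $2\pi\Z^2$.

The function $\tau\mapsto\int j(\tau)$ is therefore within $o(1)$ of $2\pi\Z^2$, uniformly in $\tau\in\R$. It is continuous, because for fixed $L$ the function $v$ is continuous in $L^2$ and bounded in $H^1$. For the data in (i), it starts at $2\pi k$, so it equals $2\pi k+o(1)$ for all times. Now cut any interval of length at least one into intervals with lengths in $[1,2]$, and apply \eqref{law} with $\zeta=1$. This proves (i).

\medskip\noindent\textbf{Sound.} By \eqref{macro}, \eqref{cont} and \eqref{apriori}, the functions $\int av\zeta$ and $\int n\zeta$ are uniformly Lipschitz in $\tau$ for smooth $\zeta$. By \eqref{strong}, $\int(a-1)v\zeta\to0$ uniformly in $\tau$. Along a subsequence, we thus have $v\to V$ in $L^4$ and $n\to n_\infty$ in distributions, locally uniformly in time. The family $n$ is equi-integrable by \eqref{apriori}, so its convergence is weak in $L^1$. We also have $|\int n\zeta|\lesssim(\int a\zeta^2)^{1/2}+o(1)$, hence $n_\infty\in L^\infty(\R,L^2)$.

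For $|v|\le2$, we have $|v\log|v|^2-v(|v|^2-1)|\lesssim(|v|^2-1)^2$. With \eqref{apriori} and \eqref{strong}, this shows that $h^{-1}av\log|v|^2-nV\to0$ in $L^1$. The limit of \eqref{macro} is therefore
\begin{equation*}
\partial_\tau V=ign_\infty V.
\end{equation*}
So $V$ is locally $H^1$ in space and time, with values in the circle. The form $\Im(\bar V\,\mathrm dV)$ is then closed, which gives $\partial_\tau\Im(\bar V\nabla V)=g\nabla n_\infty$. On the other hand, \eqref{cont} and \eqref{law} give $\partial_\tau n_\infty=2\sigma\dv\Im(\bar V\nabla V)$. Hence
\begin{equation*}
\partial_\tau^2n_\infty=2g\sigma\Delta n_\infty.
\end{equation*}
If $u_0$ is real, uniqueness gives $u(-t)=\overline{u(t)}$, so $n_\infty$ is even in time. Its $k$-th Fourier coefficient is then its initial value times $\cos(2\pi|k|\sqrt{2g\sigma}\,\tau)$. The sequence of solutions was arbitrary, and (ii) follows.
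\end{proof}

\end{document}
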